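\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Ent}{Ent}

\title{Uniqueness of cylindrical blow-ups away from a set of lower dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

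\begin{document}

\begin{abstract}
The singular set of an $n$-dimensional area-minimizing hypersurface has dimension at most $n-7$. By a theorem of Simon, the tangent cone is unique at $\cH^{n-7}$-almost every singular point.

We show that it is unique outside a set of Hausdorff dimension at most $n-8$. We also treat Type I singularities of the harmonic map heat flow from $\RR^n$ into a real-analytic target, where we prove uniqueness outside a set of dimension at most $n-4$. No integrability or nondegeneracy is assumed. The models are cylinders with conical cross-sections, and for the flow we handle them by the non-compact \L ojasiewicz--Simon method of Chodosh--Schulze.

It follows that the singular set of a minimizer consists of countably many Lipschitz pieces of dimension $n-7$, together with a set of dimension at most $n-8$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Uniqueness of tangent cones and tangent flows}
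Along a sequence of small scales about any point, a minimal submanifold converges to a cone. Whether the cone depends on the sequence is a basic open problem. Simon \cite{Si83} (cf.\ \cite{AA}) proved that it does not if one tangent cone has multiplicity one and an isolated singularity. This settles the problem for area-minimizing hypersurfaces of dimension $n\le7$.

For $n\geq8$, the tangent cones in the top stratum are cylinders $\bC_0\times\RR^{n-7}$. Uniqueness is known for particular cross-sections $\bC_0$, by work of Simon \cite{Si94}, Sz\'ekelyhidi \cite{Sz}, and Firester--Tsiamis--Wang \cite{FTW}. To our knowledge, the best result allowing all cross-sections is Simon's theorem \cite{Si95b} that uniqueness holds outside a set of $\cH^{n-7}$-measure zero.

We reduce the exceptional set by a full dimension. By an area-minimizing hypersurface we mean the boundary of a set of locally least perimeter. Tangent cones are taken in the varifold sense.

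\begin{theo}[Uniqueness for minimizers]\label{thm:min}
Let $M^n$, $n\geq8$, be an area-minimizing hypersurface in a smooth Riemannian manifold. Outside a set of Hausdorff dimension at most $n-8$, every point of $M$ has a unique tangent cone.
\end{theo}

A minimizing integral current of codimension one is locally a finite sum of such boundaries, so the theorem also applies to these currents. We do \emph{not} prove uniqueness at every point. However, the bound $n-8$ cannot be lowered without settling the case $n=8$ completely: one bad point of $M^8$ would give an $(n-8)$-plane of bad points in $M\times\RR^{n-8}$.

Theorem \ref{thm:min} is a case of a statement in arbitrary codimension. Call a point $p$ of a stationary varifold \emph{$k$-regular} if every tangent cone at $p$ that is invariant under translation along a $k$-plane $P$ has multiplicity one and is smooth away from $P$.

\begin{theo}[Uniqueness at $k$-regular points]\label{thm:var}
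Let $V$ be a stationary integral $n$-varifold in a smooth Riemannian manifold, and let $1\le k\le n-1$. The $k$-regular points at which the tangent cone is not unique form a set of Hausdorff dimension at most $k-1$.
\end{theo}

For instance, an $n$-dimensional minimizer mod $2$, with $n\geq3$ and any codimension, has unique tangent cones outside a set of dimension at most $n-3$.

The question has a parabolic form, in which the cross-section is a non-compact self-shrinker. We consider it for the harmonic map heat flow. There the singular set of a Type I solution on $\RR^n$ can have dimension $n-3$, as one sees by taking products of the shrinkers in \cite{Fan}.

\begin{theo}[Uniqueness for the heat flow]\label{thm:flow}
Let $N$ be a closed real-analytic Riemannian manifold and let $n\geq4$. Let $u:\RR^n\times[-1,0)\to N$ be a smooth solution of the harmonic map heat flow with $\sup\sqrt{-t}\,|\nabla u|<\infty$. For every $p\in\RR^n$ outside a set of Hausdorff dimension at most $n-4$, the maps $u(p+rX,r^2t)$ converge in $C^\infty_{\rm loc}(\RR^n\times(-\infty,0))$ as $r\to0$.
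\end{theo}

This covers Type I flows on flat tori. We know of no earlier result of this kind for the flow, even $\cH^{n-3}$-almost everywhere. Rates of convergence are given in Section \ref{subsec:rate}.

\subsection{The structure of the singular set}
Simon \cite{Si95b} and Naber--Valtorta \cite{NV} proved that the singular set of a minimizer is countably $(n-7)$-rectifiable. This says nothing about subsets of $\cH^{n-7}$-measure zero. Such subsets are relevant: for stable minimal hypersurfaces in smooth metrics, the singular set can be an arbitrary closed subset of a Euclidean factor \cite{Si23}. Theorem \ref{thm:min} gives the following refinement.

\begin{coro}\label{coro:struct}
For $M$ as in Theorem \ref{thm:min}, $\sing M$ is the union of a set of Hausdorff dimension at most $n-8$ and countably many sets, each bi-Lipschitz to a subset of $\RR^{n-7}$.
\end{coro}

This is analogous to the description by Colding--Minicozzi \cite{CM16} of the singular set of a mean curvature flow with round cylindrical singularities.

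\subsection{Some recent results on non-compact singularity models}
For mean curvature flow, Colding--Minicozzi \cite{CM15} proved uniqueness of round cylindrical tangent flows. Chodosh--Schulze \cite{CS} proved it for asymptotically conical ones. Their approach has been extended to higher codimension by Lee--Zhao \cite{LZ}, and the conical case of Ricci flow is treated by Li--Yan--Zhang \cite{LYZ}. The preprint \cite{OAI} covers all tangent flows at the first singular time of an embedded surface in $\RR^3$. Fang--Han \cite{FH} treat cylinders over minimal cones, under hypotheses on stability and on the kernel of the Jacobi operator.

For the harmonic map heat flow, rectifiability of the singular strata is studied in \cite{FWWZ}. For harmonic maps, uniqueness almost everywhere on the top stratum is due to Simon \cite{Si95a}, and it can fail if the target is merely smooth \cite{Wh}.

\subsection{Idea of the proofs}
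Let $\psi(p,r)$ be the amount by which the monotone density at center $p$ and scale $r$ exceeds its limit. Let $d(p,r)$ be its drop over one range of scales. A \L ojasiewicz inequality $\psi^q\le Cd$ with $q<2$ would imply uniqueness. No such inequality is known near a general cylinder. We instead prove
\begin{equation}\label{eq:intro}
\psi^q\le C\big(d+\text{failure of translation invariance along a $k$-plane}\big).
\end{equation}

For the flow, we take the main idea from \cite{CS}. Simon's finite-dimensional reduction works on a non-compact shrinker with conical ends, provided the function spaces leave the asymptotic cone free to move. We use it to construct an analytic family of conical approximate shrinkers on the cross-section. The flow itself does not lie in these spaces, so we compare it with the family in Gaussian norms. For minimal submanifolds, the cross-section is an exact cone and the reduction takes place on its link. In that setting, inequalities of the form \eqref{eq:intro} and the idea of averaging them over singular points are due to Simon \cite{Si95a,Si95b}. In both settings we lose a small power along the way and absorb it in the gap $2-q$, as in \cite{CM15,CS}.

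The second term in \eqref{eq:intro} is bounded by the drops at $k+1$ nearby points in general position (cf.\ \cite{CN}). A set of positive $\cH^k$-measure supplies such points at every small scale. Our new observation is that much less is needed. We explain this in a model situation.

\begin{lemm}[Model problem for sparse scales]\label{lemm:model}
Let $\psi_j>0$ be non-increasing and let $1<q<2$. Suppose that $\psi_j^q\le C(\psi_j-\psi_{j+1})$ for all $j$ in a set $G$ of positive lower density. Then $\psi_j=O(j^{-a})$ for $a=\frac1{q-1}>1$, and $\sum_j(\psi_j-\psi_{j+1})^{1/2}<\infty$.
\end{lemm}

\begin{proof}
The sequence $\psi_j^{1-q}$ is non-decreasing, and it gains at least $(q-1)/C$ at each $j\in G$. This gives the decay. By Cauchy--Schwarz, the terms with $2^i\le j<2^{i+1}$ contribute at most $(2^i\psi_{2^i})^{1/2}=O(2^{-i(a-1)/2})$ to the sum.
\end{proof}

Now suppose that the exceptional set has dimension greater than $k-1$. It then carries a Frostman measure $\mu$. At a positive proportion of the scales about $\mu$-almost every point, $\mu$ does not concentrate near any $(k-1)$-plane. This follows from the local entropy averages of Hochman--Shmerkin \cite{HS}. At those scales \eqref{eq:intro} closes up, but only after integration against $\mu$, and the good scales depend on the point. We deal with this by weighting each point by the number of its good scales so far.

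\subsection{Organization of the paper}
Section \ref{sec:prelim} introduces the monotone quantities. Section \ref{sec:linear} contains the linear theory on a conical shrinker. We prove \eqref{eq:intro} for the flow in Section \ref{sec:LS-flow} and for varifolds in Section \ref{sec:LS-var}. Section \ref{sec:scales} defines the good scales, and Section \ref{sec:decay} contains the averaging argument. The theorems are proved in Section \ref{sec:proofs}. Appendix \ref{app} states the standard results that we use.

\section{Geometric preliminaries}\label{sec:prelim}

\subsection{Stationary varifolds}
Theorems \ref{thm:min} and \ref{thm:var} are local. We therefore embed the ambient manifold isometrically in some $\RR^L$ and fix a small ball $\Omega\subset\RR^L$ and a small $r_0>0$. Then $V$ has bounded generalized mean curvature near $\overline\Omega$.

Let $V_{p,r}$ be the image of $V$ under $X\mapsto(X-p)/r$. For $p\in\Omega$ and $r\le r_0$, it has uniformly bounded mass in $B_4$, and its mean curvature $H$ is $O(r)$ there. We write $\perp$ for projection onto its normal space in $\RR^L$. The first variation formula for the field $\zeta X$, with $\zeta\in C^1_c(B_4)$, gives
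\begin{equation}\label{eq:first-var}
r\frac d{dr}\int\zeta\,d\|V_{p,r}\|=\int\big(\zeta H\cdot X-X^\perp\cdot\nabla\zeta\big)\,d\|V_{p,r}\|.
\end{equation}

Let $\varphi(X)=\exp(-1/(1-|X|^2))$ in $B_1$ and $\varphi=0$ elsewhere, and set $\Theta(p,r)=\int\varphi\,d\|V_{p,r}\|$. By \eqref{eq:first-var}, $\Theta(p,r)+\Lambda r$ is increasing in $r$ for a large constant $\Lambda$. Its limit $\Theta(p)$ equals $\int\varphi\,d\|\bC\|$ for every tangent cone $\bC$ at $p$. We define
\[
\psi(p,r)=\Theta(p,r)-\Theta(p)+\Lambda r.
\]
After enlarging $\Lambda$, \eqref{eq:first-var} yields
\begin{equation}\label{eq:mono-var}
r\partial_r\psi(p,r)\geq c\Big(r+\int_{B_{1/2}}|X^\perp|^2\,d\|V_{p,r}\|\Big).
\end{equation}

\subsection{The rescaled heat flow}
Embed $N$ isometrically and analytically in $\RR^\ell$. Let $\pi$ be the nearest point projection onto $N$, and let $\Pi(w)$ be the orthogonal projection onto $T_wN$. On Euclidean space of any dimension, let $\rho$ be the probability density proportional to $e^{-|X|^2/4}$. Write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2_\rho$, and $H^1_\rho$ for the associated Sobolev space. For maps $w$ into $N$, set
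\[
\cL=\Delta-\tfrac12X\cdot\nabla,\qquad
\cM(w)=\Pi(w)\cL w=\cL w+A(w)(\nabla w,\nabla w),\qquad
E(w)=\tfrac12\|\nabla w\|^2.
\]
Here $A$ is the second fundamental form of $N$ with the appropriate sign, extended smoothly and with compact support to $\RR^\ell$. A \emph{shrinker} is a smooth solution of $\cM(w)=0$.

For $u$ as in Theorem \ref{thm:flow} and $r\le r_0=\frac12$, let $w_{p,r}(X)=u(p+rX,-r^2)$. By the Type I bound and parabolic estimates, every derivative of $w_{p,r}$ is bounded uniformly in $X$, $p$ and $r$. The flow equation reads $r\partial_rw_{p,r}=-2\cM(w_{p,r})$. In this setting we take $\Omega=\RR^n$ and define
\[
\psi(p,r)=E(w_{p,r})-\lim_{r'\to0}E(w_{p,r'}).
\]
Struwe's monotonicity formula \cite{St} is then
\begin{equation}\label{eq:mono-flow}
r\partial_r\psi(p,r)=2\|\cM(w_{p,r})\|^2.
\end{equation}

\subsection{Conical estimates for shrinkers}
Write $\jp x=(1+|x|^2)^{1/2}$. A shrinker $w$ is \emph{conical} if $|\nabla w|\le C\jp x^{-1}$.

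\begin{lemm}\label{lemm:conical}
Let $w:\RR^m\to N$ be a shrinker whose derivatives of every order are bounded. If $m=2$, then $w$ is constant. If $m=3$, then $w$ is conical.
\end{lemm}

\begin{proof}
Since $\cL w$ is normal to $N$, integration by parts gives
\[
0=(\cL w,x\cdot\nabla w)=\big(\tfrac m2-1\big)\int|\nabla w|^2\rho-\tfrac14\int|x|^2|\nabla w|^2\rho.
\]
This proves the first claim.

Let $m=3$ and $U(x,t)=w(x/\sqrt{-t})$. Given $x_i\to\infty$, pass to a subsequence so that $x_i/|x_i|\to e$ and $U_i=U(\cdot+x_i,\cdot)$ converges smoothly to $U_\infty$. Dividing $2t\partial_tU_i+(x+x_i)\cdot\nabla U_i=0$ by $|x_i|$ shows that $e\cdot\nabla U_\infty=0$. So $U_\infty$ is a Type I flow on $\RR^2\times(-\infty,0)$.

The energy $E$ of its rescalings about the origin is bounded and non-decreasing in $r\in(0,\infty)$. By \eqref{eq:mono-flow}, these rescalings converge to a two-dimensional shrinker along some sequence $r\to\infty$. That shrinker is constant, so $E\equiv0$ and $U_\infty$ is constant. We conclude that $f=|\nabla w|^2$ tends to zero at infinity.

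The Bochner formula gives $\cL f\geq f-2|\cL w|^2\geq(1-Cf)f$. Outside a large ball, $1-Cf\geq\frac34$ and $\cL|x|^{-1}=\frac12|x|^{-1}$. The maximum principle thus gives $f\le C|x|^{-1}$. Next, $b=|x|^{-2}-|x|^{-5/2}$ satisfies
\[
\cL b=|x|^{-2}-\tfrac54|x|^{-5/2}+O(|x|^{-4})\le(1-Cf)b
\]
outside a larger ball. A second application of the maximum principle gives $f\le C|x|^{-2}$.
\end{proof}

\section{Linear estimates in weighted spaces}\label{sec:linear}

In this section and the next, we fix a conical shrinker $w_*:\RR^m\to N$.

\subsection{The weighted spaces}
The following are simple counterparts of the cone H\"older spaces of \cite{CS}.

\begin{defi}[Conical spaces]
Let $\cY$ and $\cX$ be the Banach spaces of measurable, respectively $C^1$, vector-valued functions on $\RR^m$ with norms
\[
\|f\|_\cY=\|\jp x^{1/2}f\|_{L^\infty},\qquad
\|v\|_\cX=\|v\|_{L^\infty}+\|\nabla v\|_\cY+\|\cL v\|_\cY.
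\]
Here $\cL v$ is taken in the sense of distributions.
\end{defi}

Every smooth function that is homogeneous of degree zero outside a ball lies in $\cX$, so no value is prescribed at infinity. Also $w_*\in\cX$, since $|\cL w_*|\le C\jp x^{-2}$. The product and chain rules show that $\cX$ is closed under products and under composition with smooth functions. By interior $W^{2,p}$ estimates, $\cX$ embeds compactly in $C^1_{\rm loc}$. A cutoff argument gives $(\cL v,v')=-(\nabla v,\nabla v')$ for $v\in\cX$ and $v'\in H^1_\rho$.

\subsection{Mapping properties}

\begin{lemm}\label{lemm:OU}
The operator $\cL:\cX\to\cY$ is Fredholm of index zero.
\end{lemm}

\begin{proof}
By integration by parts, the kernel consists of the constants, and every $f$ in the range has $\int f\rho=0$. It remains to solve $\cL v=f$ when $\int f\rho=0$ and $\|f\|_\cY\le1$.

The semigroup generated by $\cL$ is
\[
S_tf(x)=\int f\big(e^{-t/2}x+\sqrt{1-e^{-t}}\,\xi\big)\rho(\xi)\,d\xi.
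\]
Use $\jp{x+\xi}^{-1/2}\le C\jp x^{-1/2}\jp\xi^{1/2}$, and differentiate the kernel for the gradient. This gives
\[
|S_tf(x)|\le C\jp{e^{-t/2}x}^{-1/2},\qquad
|\nabla S_tf(x)|\le\frac{Ce^{-t/2}}{\sqrt{1-e^{-t}}}\jp{e^{-t/2}x}^{-1/2}.
\]
Since $\int(S_tf)\rho=0$, the second bound implies $|S_tf(x)|\le Ce^{-t/2}\jp x$ for $t\geq1$.

The function $v=-\int_0^\infty S_tf\,dt$ solves $\cL v=f$. Note that $\jp{e^{-t/2}x}\geq e^{-t/2}\jp x$. Integrating the gradient bound therefore gives $\|\nabla v\|_\cY\le C$. Splitting the integral for $v$ at $t=1+2\log\jp x$ gives $|v|\le C$.
\end{proof}

\subsection{The Jacobi operator}
Put $\Pi_*=\Pi(w_*)$. We call $v$ \emph{tangent} if $\Pi_*v=v$. Since $\Pi_*\in\cX$, there are splittings $\cX=\cX^T\oplus\cX^\perp$ and $\cY=\cY^T\oplus\cY^\perp$. The tangential part of the linearization of $\cM$ at $w_*$ is
\[
Jv=\Pi_*\cL v+Qv,\qquad Qv=\Pi_*\big(D\Pi(w_*)v\big)\cL w_*.
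\]
Because $\cL w_*$ is normal, the potential $Q$ is symmetric on tangent vectors. It satisfies $|Q|\le C\jp x^{-2}$.

\begin{prop}\label{prop:linear}
There are smooth, compactly supported, tangent $e_1,\dots,e_I$ so that
\[
\cT(v,\lambda)=\Big(Jv+\sum_i\lambda_ie_i,\ (v,e_1),\dots,(v,e_I)\Big)
\]
is an isomorphism from $\cX^T\times\RR^I$ to $\cY^T\times\RR^I$. Moreover, if $v\in H^1_\rho$ is tangent and $\cT(v,\lambda)=0$ in the sense of distributions, then $(v,\lambda)=0$.
\end{prop}

\begin{proof}
The block diagonal operator $\Pi_*\cL\Pi_*+(1-\Pi_*)\cL(1-\Pi_*)$ differs from $\cL$ by a first order operator with coefficients $O(\jp x^{-1})$. Such an operator is compact from $\cX$ to $\cY$. By Lemma \ref{lemm:OU}, both blocks are Fredholm and their indices sum to zero.

Each block is symmetric in $L^2_\rho$, so its kernel annihilates its range and its index is at most zero. Hence both indices vanish. Since $Q$ is also compact, $J:\cX^T\to\cY^T$ has index zero.

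Let $\phi_1,\dots,\phi_I$ be a basis of $\ker J$. Choose a compactly supported cutoff $\chi\geq0$ for which the matrix $(\chi\phi_i,\phi_j)$ is positive definite, and set $e_i=\chi\phi_i$. Then $\cT$ has index zero. If $\cT(v,\lambda)=0$, pairing the first component with each $\phi_j$ gives $\lambda=0$. Then $v\in\ker J$ is orthogonal to each $e_i$, so $v=0$. Thus $\cT$ is an isomorphism.

Now let $v\in H^1_\rho$ be a distributional solution. By density, the equation can be tested against tangent elements of $H^1_\rho$. Testing against the $\phi_j$ again gives $\lambda=0$. Write any tangent $f\in C^\infty_c$ as $J\phi+\sum\lambda_i'e_i$ with $\phi\in\cX^T$. Then $(v,f)=(v,J\phi)=0$, so $v=0$.
\end{proof}

\section{The \L ojasiewicz--Simon inequality for cylinders over conical shrinkers}\label{sec:LS-flow}

\subsection{The finite-dimensional reduction}

\begin{prop}\label{prop:family}
For small $\xi\in\RR^I$, there are maps $w_\xi\in\cX$ with values in $N$ and vectors $\lambda(\xi)\in\RR^I$ with the following properties. They depend analytically on $\xi$, with $w_0=w_*$ and $\lambda(0)=0$, and
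\[
\cM(w_\xi)=-\sum_i\lambda_i(\xi)\Pi(w_\xi)e_i,\qquad(w_\xi-w_*,e_i)=\xi_i.
\]
For some $\theta\in(0,\frac12)$, we have $|E(w_\xi)-E(w_*)|^{1-\theta}\le C|\lambda(\xi)|$.
\end{prop}

\begin{proof}
For small $v\in\cX^T$ put $w=\pi(w_*+v)$, and consider the map
\[
(v,\lambda)\mapsto\Big(\Pi_*\Pi(w)\big(\cL w+\textstyle\sum_i\lambda_ie_i\big),\ (w-w_*,e_1),\dots,(w-w_*,e_I)\Big)\in\cY^T\times\RR^I.
\]
The functions $\pi$ and $\Pi$ extend holomorphically to a complex neighborhood of $N$. By the chain rule, our map therefore extends holomorphically to a ball in the complexified space. Its derivative at the origin is $\cT$.

Let $(w_\xi,\lambda(\xi))$ correspond to the preimage of $(0,\xi)$ under the analytic inverse function theorem. Since $\Pi_*$ is injective on $T_wN$ for $w$ near $w_*$, the stated equations hold. Finally, $E(w_\xi)$ is analytic in $\xi$, and
\[
\partial_{\xi_j}E(w_\xi)=-(\cM(w_\xi),\partial_{\xi_j}w_\xi)=\sum_i\lambda_i\,(e_i,\partial_{\xi_j}w_\xi)=\lambda_j.
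\]
The last claim is thus the \L ojasiewicz inequality, Theorem \ref{thm:loj}(1).
\end{proof}

\subsection{Passing to the cylinder}
Write $X=(x,y)\in\RR^m\times\RR^k$, and regard functions of $x$ as functions of $X$. This does not change their Gaussian norms. In the next result, nothing is assumed about the behavior of $w$ at infinity beyond derivative bounds.

\begin{theo}[The inequality with a splitting error]\label{thm:LS-flow}
Given $K$, there are $\eps,C>0$ so that if $w:\RR^{m+k}\to N$ is smooth, $|\nabla w|+|\nabla^2w|\le K$, and $\|w-w_*\|\le\eps$, then
\[
|E(w)-E(w_*)|^{1-\theta}\le C\big(\|\cM(w)\|+\|\nabla_yw\|\big).
\]
\end{theo}

\begin{proof}
Set $\delta=\|\cM(w)\|+\|\nabla_yw\|$ and $\xi_i=(w-w_*,e_i)$. Let $\lambda=\lambda(\xi)$ and $v=w-w_\xi$, so that $(v,e_i)=0$. We claim that for small $\eps$,
\begin{equation}\label{eq:compare}
\|v\|_{H^1_\rho}+|\lambda|\le C\delta.
\end{equation}

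Subtracting the equations for $w$ and $w_\xi$ gives
\begin{equation}\label{eq:diff}
\cL v+B\cdot\nabla v+B'v=\cM(w)+\sum_i\lambda_i\Pi(w_\xi)e_i.
\end{equation}
The coefficients $B,B'$ come from differentiating $A(w)(\nabla w,\nabla w)$ along the segment from $w_\xi$ to $w$. They are bounded in terms of $K$ and $w_*$. Pairing \eqref{eq:diff} with $v$, we find
\begin{equation}\label{eq:garding}
\|\nabla v\|\le C(\delta+|\lambda|+\|v\|).
\end{equation}

Suppose that \eqref{eq:compare} fails. Then there are maps $w^j\to w_*$ in $L^2_\rho$ for which the left side $s_j$ of \eqref{eq:compare} exceeds $j\delta_j$. The derivative bounds give $w^j\to w_*$ in $C^1_{\rm loc}$. After passing to a subsequence, $\lambda^j/s_j\to\hat\lambda$, and $v^j/s_j\to\hat v$ weakly in $H^1_\rho$ and strongly in $L^2_\rho$ (Lemma \ref{lemm:standard}(1)). By \eqref{eq:garding}, $(\hat v,\hat\lambda)\neq0$.

The limit $\hat v$ is independent of $y$, because $\|\nabla_yv^j\|\le\delta_j$. It is tangent, because the difference of two points of $N$ satisfies
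\begin{equation}\label{eq:normal}
|(1-\Pi(w_\xi))v|\le C|v|^2.
\end{equation}
The coefficients in \eqref{eq:diff} converge locally uniformly to those of the linearization at $w_*$. Passing to the limit and taking the tangential part gives $J\hat v=\sum\hat\lambda_ie_i$. Also $(\hat v,e_i)=0$. Thus $\cT(\hat v,-\hat\lambda)=0$, contrary to Proposition \ref{prop:linear}. This proves \eqref{eq:compare}.

The tangential part of $\cL w_\xi$ is $O(|\lambda|)$ and its normal part is bounded. By \eqref{eq:normal} and \eqref{eq:compare},
\[
|E(w)-E(w_\xi)|=\big|-(\cL w_\xi,v)+\tfrac12\|\nabla v\|^2\big|\le C\delta^2.
\]
Proposition \ref{prop:family} and \eqref{eq:compare} give $|E(w_\xi)-E(w_*)|\le C\delta^{1/(1-\theta)}$. Since $\delta$ is bounded in terms of $K$ and $\frac1{1-\theta}<2$, the theorem follows.
\end{proof}

\section{The \L ojasiewicz--Simon inequality for cylinders over regular cones}\label{sec:LS-var}

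We return to the varifold $V$. For a $k$-plane $P\subset\RR^L$ with orthonormal basis $e_1,\dots,e_k$, define
\[
\cD(p,r,P)=r+\int_{B_4}\Big(|X^\perp|^2+\sum_{j=1}^k|e_j^\perp|^2\Big)\,d\|V_{p,r}\|.
\]
The following is a version of the estimates in \cite{Si95a,Si95b}. We give a proof in the form that we need.

\begin{theo}[The inequality near a regular cylinder]\label{thm:LS-var}
Suppose that $r_i\to0$, $P_i\to P$, and $V_{p,r_i}\to\bC$. Assume that $\bC$ is invariant along $P$, has multiplicity one, and is smooth away from $P$. Then there are $q\in(1,2)$ and $C$ so that, for all large $i$,
\[
\psi(p,r_i)^q\le C\,\cD(p,r_i,P_i).
\]
\end{theo}

\begin{proof}
After a convergent sequence of rotations, we may assume that $P_i=P=\{0\}\times\RR^k$. Write $V'$ for the rotated $V_{p,r_i}$ and $\cD$ for the corresponding error, which is bounded. Write $X=(x,y)$, identify $x$ with $(x,0)$, and set $\varrho=|x|$ and $m=n-k$. Then $\bC=\bC_0\times\RR^k$, where $\bC_0$ is the cone over a smooth closed minimal submanifold $\Gamma^{m-1}$ of the unit sphere. Since $x^\perp=X^\perp-\sum y_je_j^\perp$, we have $\int_{B_4}|x^\perp|^2\,d\|V'\|\le C\cD$.

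We first move the density away from the axis. View $\varphi$ as a function of $(\varrho,y)$. Choose $\chi\in C_c^\infty(1,2)$ with $\int\chi(\varrho)\varrho^{m-1}d\varrho=1$, and put
\[
g(y)=\int_0^\infty\varphi(\varrho,y)\varrho^{m-1}d\varrho,\qquad
\Phi=\varphi-\chi(\varrho)g(y),\qquad
\zeta(x,y)=\int_0^1\Phi(tx,y)\,t^{m-1}dt.
\]
Then $\zeta$ is smooth, depends only on $(\varrho,y)$, and satisfies $m\zeta+x\cdot\nabla\zeta=\Phi$. It is supported in $\{\varrho\le2,|y|\le1\}$, because $\int_0^\infty\Phi\,\varrho^{m-1}d\varrho=0$. The tangential divergence of $\zeta x$ is
\[
\Div_{V'}(\zeta x)=\Phi+\zeta\sum_j|e_j^\perp|^2-\frac{\partial_\varrho\zeta}{\varrho}|x^\perp|^2-\sum_j(\partial_{y_j}\zeta)\,x^\perp\cdot e_j^\perp.
\]
Since $|H|\le Cr_i\le C\cD$, the first variation formula gives
\begin{equation}\label{eq:move}
\Theta(p,r_i)=\int\chi(\varrho)g(y)\,d\|V'\|+O(\cD).
\end{equation}

By Allard's theorem and elliptic regularity, in the region $\{\frac12\le\varrho\le3,\ |y|\le2\}$ the varifold $V'$ is a smooth multiplicity one submanifold. It is parametrized by
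\[
G(\omega,\varrho,y)=(\varrho\sigma,y),\qquad\sigma=\frac{\omega+f(\omega,\varrho,y)}{|\omega+f(\omega,\varrho,y)|},\qquad\omega\in\Gamma,
\]
where $f$ is normal to $\bC_0$ and tends to zero in every $C^l$ norm as $i\to\infty$. Let $\Gamma_{\varrho,y}$ be the image of $\sigma(\cdot,\varrho,y)$, and put $e_0=x/\varrho$.

The vectors $e_0,\dots,e_k$ are orthonormal and are the ambient gradients of $\varrho,y_1,\dots,y_k$. So the Jacobian of $(\varrho,y)$ along $V'$ is
\[
\det\big(\delta_{ab}-e_a^\perp\cdot e_b^\perp\big)^{1/2}=1+O\Big(\sum_{a=0}^k|e_a^\perp|^2\Big).
\]
The coarea formula turns \eqref{eq:move} into
\[
\Theta(p,r_i)=\int\chi(\varrho)g(y)\varrho^{m-1}\cH^{m-1}(\Gamma_{\varrho,y})\,d\varrho\,dy+O(\cD).
\]
Replacing $\Gamma_{\varrho,y}$ by $\Gamma$ in this integral gives $\int\varphi\,d\|\bC\|=\Theta(p)$. Hence
\begin{equation}\label{eq:slices}
\psi(p,r_i)\le C\cD+C\sup_{\varrho,y}\big|\cH^{m-1}(\Gamma_{\varrho,y})-\cH^{m-1}(\Gamma)\big|.
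\end{equation}
If $m=1$ the last term vanishes and we are done. Assume that $m\geq2$.

Since $\partial_\varrho G$ and $\partial_{y_j}G$ are tangent, we have
\[
e_0^\perp=-\varrho(\partial_\varrho\sigma)^\perp,\qquad e_j^\perp=-\varrho(\partial_{y_j}\sigma)^\perp.
\]
As $f$ is $C^1$-small, this gives $|\partial_\varrho f|+|\nabla_yf|\le C\sum_a|e_a^\perp|$. Thus $\|(\partial_\varrho f,\nabla_yf)\|_{L^2}^2\le C\cD$. Let $\theta$ be the exponent for $\Gamma$ in Theorem \ref{thm:loj}(2). By Lemma \ref{lemm:standard}(2),
\begin{equation}\label{eq:C1}
\|(\partial_\varrho f,\nabla_yf)\|_{C^1}\le C\cD^{(1-\theta/2)/2}.
\end{equation}

Fix $(\varrho',y')$, and compare $f$ with the function $f(\omega,\varrho',y')$, which does not depend on $(\varrho,y)$. The graph of the latter is the product of $\RR^k$ with the cone over $\Gamma_{\varrho',y'}$. Along the slice $(\varrho,y)=(\varrho',y')$, the $2$-jets of the two functions differ by at most a multiple of \eqref{eq:C1}. The same is then true of the mean curvature vectors of their graphs. Since $|H|\le C\cD$, the mean curvature of $\Gamma_{\varrho',y'}$ in the sphere is at most $C\cD^{(1-\theta/2)/2}$.

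Theorem \ref{thm:loj}(2) and \eqref{eq:slices} now give the claim with $q=\frac{2(1-\theta)}{1-\theta/2}\in(1,2)$.
\end{proof}

\section{Defining the relevant scales}\label{sec:scales}

This section and the next do not refer to any equation.

\subsection{Excess functions and \L ojasiewicz points}

\begin{defi}[Excess function]
Let $\Omega\subset\RR^L$ be open and let $0<r_0\le\frac12$. An \emph{excess function} is a bounded function $\psi:\Omega\times(0,r_0]\to[0,\infty)$ with the following properties:
\begin{enumerate}
\item it is non-decreasing in $r$ and tends to zero as $r\to0$;
\item it is lower semicontinuous in $p$;
\item its \emph{drop} $d(p,r)=\psi(p,r)-\psi(p,r/32)$ is continuous in $p$.
\end{enumerate}
\end{defi}

Both functions $\psi$ of Section \ref{sec:prelim} are excess functions. Indeed, each is a supremum of continuous functions of $p$, and the limiting density cancels in $d$.

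\begin{defi}[Spread points]
Points $p_0,\dots,p_k$ are \emph{$(\alpha,r)$-spread} if, for each $i\geq1$, we have $|p_i-p_0|\le r/8$ and the distance from $p_i$ to the affine span of $p_0,\dots,p_{i-1}$ is at least $\alpha r$.
\end{defi}

By Gram--Schmidt, the span of the vectors $(p_i-p_0)/r$ then has an orthonormal basis of linear combinations of these vectors, with coefficients bounded in terms of $\alpha$ and $k$.

\begin{defi}[\L ojasiewicz point]\label{defi:loj-pt}
A point $p\in\Omega$ is a \emph{$k$-\L ojasiewicz point} if there are $q\in(1,2)$ and $r_p>0$ with the following property. For every $\alpha>0$ there is $C$ so that
\begin{equation}\label{eq:loj-pt}
\psi(p,r)^q\le C\sum_{i=0}^kd(p_i,r)
\end{equation}
whenever $r\le r_p$ and the points $p_0=p,p_1,\dots,p_k\in\Omega$ are $(\alpha,r)$-spread.
\end{defi}

\subsection{Thick scales of a measure}
Fix an integer $b\geq32$, a number $\eta\in(0,1)$, and a probability measure $\mu$ on $\RR^L$. The cubes of generation $j$ are the standard half-open $b$-adic cubes of side $b^{-j}$. Let $Q_j(p)$ be the one containing $p$.

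\begin{defi}[Thick cube]
A cube $Q$ of generation $j$ is \emph{thick} if, for every affine $(k-1)$-plane $F$,
\[
\mu\big(\{p\in Q:\dist(p,F)>b^{-j-1}\}\big)>\eta\,\mu(Q).
\]
\end{defi}

The next lemma is an instance of local entropy averaging \cite{HS}.

\begin{lemm}[Thick scales are frequent]\label{lemm:thick}
Given $s>k-1$, there are $b$ and $\eta$, depending only on $s,k,L$, with the following property. If $\mu(B_r(p))\le Cr^s$ for all $p$ and $r$, then for $\mu$-almost every $p$ the set of $j$ for which $Q_j(p)$ is thick has positive lower density.
\end{lemm}

\begin{proof}
For a cube $Q$ with $\mu(Q)>0$, let $\Ent(Q)\le L$ be the entropy, in base $b$, of the probability vector $\mu(Q')/\mu(Q)$ indexed by the $b^L$ children $Q'$ of $Q$. If $Q$ is not thick, a fraction at least $1-\eta$ of its mass lies in at most $C_Lb^{k-1}$ children. Separating those children from the others gives
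\[
\Ent(Q)\le\log_b2+\log_b(C_Lb^{k-1})+\eta L.
\]
Choose $b$ large and $\eta$ small so that the right side is at most $s'=(s+k-1)/2<s$.

The function $\xi_j(p)=\log_b\big(\mu(Q_j(p))/\mu(Q_{j+1}(p))\big)$ has average $\Ent(Q)$ over each cube $Q$ of generation $j$. Its second moment is bounded in terms of $b$ and $L$. So the functions $\xi_j-\Ent(Q_j)$ are martingale differences with bounded variance. By the strong law of large numbers, their Ces\`aro means tend to zero almost everywhere.

The sum of the $\xi_j$ telescopes, and the growth bound on $\mu$ gives $\sum_{j<J}\xi_j(p)\geq sJ-C(p)$. Therefore
\[
\liminf_{J\to\infty}\frac1J\sum_{j<J}\Ent(Q_j(p))\geq s
\]
almost everywhere. The thick scales thus have lower density at least $(s-s')/L$.
\end{proof}

\section{Decay away from a set of dimension $k-1$}\label{sec:decay}

\begin{theo}[Decay of the excess]\label{thm:decay}
Let $\psi$ be an excess function and let $k\geq1$. Outside a set of Hausdorff dimension at most $k-1$, every $k$-\L ojasiewicz point $p$ satisfies
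\begin{equation}\label{eq:decay}
\psi(p,r)=O(|\log r|^{-a})\quad\text{as }r\to0,\quad\text{for some }a=a(p)>1.
\end{equation}
\end{theo}

\begin{proof}
We may normalize so that $\psi\le1$. Let $Z$ be the set of $p\in\Omega$ where \eqref{eq:decay} fails. By lower semicontinuity, its complement is a countable union of relatively closed sets, so $Z$ is Borel. Suppose that the $k$-\L ojasiewicz points in $Z$ have dimension greater than some $s>k-1$. Take $b$ and $\eta$ from Lemma \ref{lemm:thick}, and set
\[
\alpha=\frac1{8\sqrt L\,b},\qquad r_j=8\sqrt L\,b^{-j}.
\]

For $l\geq2$, let $A_l$ be the set of $p$ at which \eqref{eq:loj-pt} holds for this $\alpha$, with $q=2-1/l$ and $C=l$, for all $r\le\min\{r_0,1/l\}$. Each $A_l$ is closed in $\Omega$: translate a given tuple, and use the semicontinuity of $\psi$ and the continuity of $d$. Every $k$-\L ojasiewicz point lies in some $A_l$. Hence $Z\cap A_l$ has dimension greater than $s$ for some $l$, which we fix. By Lemma \ref{lemm:standard}(3), there is a probability measure $\mu$ with compact support in $Z\cap A_l$ and with $\mu(B_r(p))\le Cr^s$.

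Fix $j_0$ with $r_{j_0}\le\min\{r_0,1/l\}$. For $j\geq j_0$ put $\psi_j=\psi(\cdot,r_j)$ and $d_j=\psi_j-\psi_{j+1}$. Since $b\geq32$, we have $d(\cdot,r_j)\le d_j$. We claim that there is $C_0$ so that every thick cube $Q$ of generation $j\geq j_0$ satisfies
\begin{equation}\label{eq:cube}
\int_Q\psi_j^q\,d\mu\le C_0\int_Qd_j\,d\mu.
\end{equation}

Let $\bar d$ be the $\mu$-average of $d_j$ over $Q$. By Markov's inequality, $d_j\le2\bar d/\eta$ on $Q$ outside a set of measure at most $\frac\eta2\mu(Q)$. Let $p_0\in Q\cap\operatorname{spt}\mu$. By thickness, we can successively choose $p_1,\dots,p_k\in Q\cap\operatorname{spt}\mu$ with $d_j(p_i)\le2\bar d/\eta$, each at distance more than $b^{-j-1}=\alpha r_j$ from the affine span of its predecessors. These points are $(\alpha,r_j)$-spread. Since $p_0\in A_l$,
\[
\psi_j(p_0)^q\le l\big(d_j(p_0)+2k\bar d/\eta\big).
\]
Integrating in $p_0$ proves \eqref{eq:cube}.

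Let $g_j(p)=1$ if $Q_j(p)$ is thick and $g_j(p)=0$ otherwise. Define
\[
n_j=1+\sum_{i=j_0}^jg_i,\qquad n_{j_0-1}=1.
\]
Both $g_j$ and $n_j$ are constant on the cubes of generation $j$. For any exponent $a$, we may therefore multiply \eqref{eq:cube} by $n_j^a$ and sum over the thick cubes, to get
\begin{equation}\label{eq:weighted}
\int g_jn_j^a\psi_j^q\,d\mu\le C_0\int n_j^ad_j\,d\mu.
\end{equation}

Fix $1<a<1/(q-1)$ and let $q'=q/(q-1)$, so that $a-q'<-1$. Note that $n_j^a-n_{j-1}^a\le ag_jn_j^{a-1}$. Summation by parts and Young's inequality give, pointwise,
\[
\sum_{j=j_0}^Jn_j^ad_j\le1+a\sum_{j=j_0}^Jg_jn_j^{a-1}\psi_j
\le1+\frac1{2C_0}\sum_{j=j_0}^Jg_jn_j^a\psi_j^q+C\sum_{j=j_0}^Jg_jn_j^{a-q'}.
\]
At the indices with $g_j=1$, the $n_j$ are distinct integers. So the last sum is at most $\sum_{i\geq1}i^{a-q'}<\infty$. Integrate, and use \eqref{eq:weighted} to absorb the middle term into the left side. Letting $J\to\infty$, we obtain
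\[
\int\sum_{j\geq j_0}n_j^ad_j\,d\mu<\infty.
\]

By Lemma \ref{lemm:thick}, for $\mu$-almost every $p$ we have $n_j(p)\geq c(p)j$ for large $j$. At such points $\sum j^ad_j(p)<\infty$, and hence $\psi_j(p)=\sum_{i\geq j}d_i(p)=O(j^{-a})$. By monotonicity in $r$, this is \eqref{eq:decay}. But $\mu$ is supported in $Z$, a contradiction.
\end{proof}

\section{Uniqueness of blow-ups: proofs of Theorems \ref{thm:min}, \ref{thm:var} and \ref{thm:flow}}\label{sec:proofs}

For either of our excess functions, \eqref{eq:decay} implies
\begin{equation}\label{eq:length}
\int_0^r\big(t\,\partial_t\psi(p,t)\big)^{1/2}\frac{dt}t=O\big(|\log r|^{-(a-1)/2}\big).
\end{equation}
This follows as in Lemma \ref{lemm:model}, by applying Cauchy--Schwarz on the intervals $2^i\le|\log t|\le2^{i+1}$. It remains to identify the \L ojasiewicz points.

\subsection{Stationary varifolds}

\begin{lemm}\label{lemm:var-pt}
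Every $k$-regular point of $V$ in $\Omega$ is a $k$-\L ojasiewicz point.
\end{lemm}

\begin{proof}
Let $p$ be $k$-regular. We claim that there are $q\in(1,2)$ and $C$ so that, for all small $r$ and all $k$-planes $P$,
\begin{equation}\label{eq:uniform-var}
\psi(p,r)^q\le C\,\cD(p,r,P).
\end{equation}
Otherwise there are $r_i\to0$ and $P_i$ with $\psi(p,r_i)^{2-1/i}>i\,\cD(p,r_i,P_i)$. In particular $\cD(p,r_i,P_i)\to0$. Pass to a subsequence so that $P_i\to P$ and $V_{p,r_i}$ converges to a tangent cone $\bC$.

Every $e\in P$ is tangent to $\bC$ almost everywhere. The first variation formula for the fields $\zeta e$ then shows that $\bC$ is invariant along $P$. By $k$-regularity, Theorem \ref{thm:LS-var} applies. Since $\psi(p,r_i)\to0$, it contradicts the choice of $r_i$. This proves \eqref{eq:uniform-var}.

Now let $p_0=p,p_1,\dots,p_k$ be $(\alpha,r)$-spread, and let $P$ be the span of the $p_i-p$. Integrating \eqref{eq:mono-var} over $[r/2,r]$ gives
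\[
r+r^{-n-2}\int_{B_{r/4}(p_i)}|(X-p_i)^\perp|^2\,d\|V\|\le Cd(p_i,r).
\]
Each of these balls contains $B_{r/8}(p)$, and $(p_i-p)^\perp=(X-p)^\perp-(X-p_i)^\perp$. Hence
\[
\cD(p,r/32,P)\le C(\alpha)\sum_id(p_i,r).
\]
Since $\psi(p,r)=\psi(p,r/32)+d(p,r)$ and $d$ is bounded, \eqref{eq:loj-pt} follows from \eqref{eq:uniform-var}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:var}]
By Lemma \ref{lemm:var-pt} and Theorem \ref{thm:decay}, \eqref{eq:length} holds at every $k$-regular $p\in\Omega$ outside a set of dimension at most $k-1$. For $\zeta\in C^1_c(B_{1/2})$, \eqref{eq:first-var} and \eqref{eq:mono-var} give
\[
\Big|r\frac d{dr}\int\zeta\,d\|V_{p,r}\|\Big|\le C\|\zeta\|_{C^1}\big(r\partial_r\psi(p,r)\big)^{1/2}.
\]
So at these points $\int\zeta\,d\|V_{p,r}\|$ converges as $r\to0$. All tangent cones at $p$ then have the same weight measure in $B_{1/2}$. Being integral cones, they coincide. Covering by countably many balls $\Omega$ finishes the proof.
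\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:min}]
By Theorem \ref{thm:GMT}, a tangent cone to $M$ that is invariant along an $(n-7)$-plane has the form $\bC_0\times\RR^{n-7}$, where $\bC_0$ is a seven-dimensional minimizing cone of multiplicity one. The singular set of $\bC_0$ is discrete and dilation invariant, so it is contained in $\{0\}$. Thus every point is $(n-7)$-regular, and Theorem \ref{thm:var} applies.
\end{proof}

For minimizers mod $2$, the same reasoning shows that every point is $(n-2)$-regular.

\subsection{The heat flow}

\begin{lemm}\label{lemm:flow-pt}
For $u$ as in Theorem \ref{thm:flow} and $k=n-3$, every $p\in\RR^n$ is a $k$-\L ojasiewicz point.
\end{lemm}

\begin{proof}
We claim that there are $\theta\in(0,\frac12)$ and $C$ so that, for all small $r$ and all $k$-planes $P$,
\begin{equation}\label{eq:uniform-flow}
\psi(p,r)^{1-\theta}\le C\big(\|\cM(w_{p,r})\|+\|\nabla_Pw_{p,r}\|\big).
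\end{equation}
Otherwise \eqref{eq:uniform-flow} fails with $\theta=1/i$ and $C=i$ along some $r_i\to0$ and $P_i$. After rotating each $P_i$ to $\{0\}\times\RR^k$, a subsequence of the $w_{p,r_i}$ converges smoothly on compact sets, and hence in $H^1_\rho$. The limit $w_*$ is a shrinker with bounded derivatives that depends only on $x\in\RR^3$. It is conical by Lemma \ref{lemm:conical}, and $\psi(p,r_i)=E(w_{p,r_i})-E(w_*)$. This contradicts Theorem \ref{thm:LS-flow}, and \eqref{eq:uniform-flow} follows.

Let $p_0=p,p_1,\dots,p_k$ be $(\alpha,r)$-spread. Let $P$ be the span of the $p_i-p$, and put $D=\sum_id(p_i,r)$, which is bounded. By \eqref{eq:mono-flow}, there is $r'\in[r/32,r]$ with $\sum_i\|\cM(w_{p_i,r'})\|^2\le D$.

Put $w=w_{p,r'}$ and $h_i=(p_i-p)/r'$, so that $|h_i|\le4$. Since $w_{p_i,r'}=w(\cdot+h_i)$, we have
\[
f_i(X):=\cM(w_{p_i,r'})(X-h_i)=\cM(w)(X)+\tfrac12h_i\cdot\nabla w(X).
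\]
Here $\int|f_i|^2\rho(X-h_i)\,dX\le D$. Moreover $|f_i|\le C\jp X$ and $\rho(X)/\rho(X-h_i)\le Ce^{2|X|}$. H\"older's inequality therefore gives $\|f_i\|^2\le CD^{1-\theta/2}$. It follows that
\[
\|\cM(w)\|^2+\|\nabla_Pw\|^2\le C(\alpha)D^{1-\theta/2}.
\]
Apply \eqref{eq:uniform-flow} at scale $r'$, and use $\psi(p,r)\le\psi(p,r')+D$. We obtain \eqref{eq:loj-pt} with $q=\frac{2(1-\theta)}{1-\theta/2}\in(1,2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
By Lemma \ref{lemm:flow-pt} and Theorem \ref{thm:decay}, \eqref{eq:length} holds outside a set of dimension at most $n-4$. By \eqref{eq:mono-flow}, $\|r\partial_rw_{p,r}\|^2=2r\partial_r\psi(p,r)$. So at these points $w_{p,r}$ converges in $L^2_\rho$ as $r\to0$. The uniform derivative bounds give convergence in $C^\infty_{\rm loc}$. Since $u(p+rX,r^2t)=w_{p,r\sqrt{-t}}(X/\sqrt{-t})$, the theorem follows.
\end{proof}

\subsection{Rate of convergence}\label{subsec:rate}
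The proofs give a rate at every point where they give uniqueness. Let $\bC_p$ be the tangent cone, or $w_p$ the limit of the $w_{p,r}$, and put $\beta=(a(p)-1)/2>0$. By \eqref{eq:length},
\[
\Big|\int\zeta\,d\|V_{p,r}\|-\int\zeta\,d\|\bC_p\|\Big|\le C_p\|\zeta\|_{C^1}|\log r|^{-\beta},\qquad
\|w_{p,r}-w_p\|\le C_p|\log r|^{-\beta},
\]
respectively, for small $r$ and $\zeta\in C^1_c(B_{1/2})$.

\subsection{Proof of Corollary \ref{coro:struct}}
Remove from $\sing M$ the exceptional set of Theorem \ref{thm:min} and the points at which no tangent cone is invariant along an $(n-7)$-plane. By Theorem \ref{thm:GMT}, we have removed a set of dimension at most $n-8$. Each remaining point $p$ has a unique tangent cone, which has multiplicity one and is smooth away from an $(n-7)$-plane $P_p$.

There is $r(p)>0$ so that
\[
\dist(p'-p,P_p)\le\tfrac14|p'-p|\qquad\text{for all }p'\in\sing M\cap B_{r(p)}(p).
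\]
Indeed, if this failed along $p_i'\to p$, then rescaling by $|p_i'-p|$ would give singular points converging to a smooth multiplicity one point of the cone. Allard's theorem rules this out.

Now divide the remaining points into countably many sets with the following two properties. On each set, the projections onto the planes $P_p$ are within $\frac14$ of the projection onto a fixed plane $P$. The diameter of each set is less than the infimum of $r(p)$ over it. Orthogonal projection onto $P$ is then bi-Lipschitz on each set. \qed

\appendix

\section{Standard results}\label{app}

\begin{theo}[\L ojasiewicz inequalities]\label{thm:loj}\leavevmode
\begin{enumerate}
\item \textup{(\cite{Lo})} If $f$ is real-analytic near $0\in\RR^I$, there is $\theta\in(0,\frac12)$ so that $|f-f(0)|^{1-\theta}\le C|\nabla f|$ near $0$.
\item \textup{(\cite{Si83})} If $\Gamma^{m-1}$ is a smooth closed minimal submanifold of a round sphere, there is $\theta\in(0,\frac12)$ so that every sufficiently $C^3$-small normal graph $\Gamma'$ over $\Gamma$ satisfies
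\[
|\cH^{m-1}(\Gamma')-\cH^{m-1}(\Gamma)|^{1-\theta}\le C\|H_{\Gamma'}\|_{L^2}.
\]
\end{enumerate}
\end{theo}

\begin{lemm}\label{lemm:standard}\leavevmode
\begin{enumerate}
\item The inclusion $H^1_\rho\subset L^2_\rho$ is compact, as one sees from the Hermite expansion.
\item On a compact Lipschitz domain in a manifold, for every $\kappa\in(0,1)$ there is $l$ so that $\|f\|_{C^1}\le C\|f\|_{L^2}^{1-\kappa}\|f\|_{C^l}^\kappa$.
\item \textup{(Frostman; \cite[Theorem 8.8]{Ma})} A Borel subset of $\RR^L$ of Hausdorff dimension greater than $s$ contains the compact support of a probability measure $\mu$ with $\mu(B_r(p))\le Cr^s$ for all $p$ and $r$.
\end{enumerate}
\end{lemm}

\begin{theo}[See \cite{Fe,SiGMT,Wh97}]\label{thm:GMT}
Tangent cones of area-minimizing hypersurfaces, and of minimizers mod $2$, have multiplicity one and are minimizing in the same sense. So are the cross-sections of cylindrical tangent cones. Seven-dimensional minimizing hypersurfaces and two-dimensional minimizers mod $2$ have discrete singular sets. For a stationary integral varifold, the points at which no tangent cone is invariant along a $k$-plane form a set of Hausdorff dimension at most $k-1$.
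\end{theo}

\end{document}
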